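\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Mst}{\mathfrak{M}}
\newcommand{\Msp}{\mathcal{M}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\IC}{\mathcal{IC}}
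\newcommand{\Ho}{\mathcal{H}}
\newcommand{\HO}{\mathbf{H}}
\newcommand{\IH}{\mathbf{IH}}
\newcommand{\FT}{\mathbf{F}}
\newcommand{\JH}{\mathtt{JH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Gl}{GL}
\DeclareMathOperator{\PGl}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\pr}{pr}

\title{Intersection cohomology of character stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the intersection complex of the stack of local systems on a Riemann surface. For a closed surface of large genus and any semisimple group, it is locally obtained by Fourier transform from a projective variety that does not depend on the genus, the wonderful compactification of a Lie algebra. We deduce that, for every genus $g\geq 2$, every simple Hodge structure arising from a smooth projective variety over $\Qbar$ occurs, up to Tate twist, in the intersection cohomology of the stack of local systems of some rank. In particular the PI=WI conjecture, in its usual form, is false for stacks. When the surface has a puncture with strongly regular semisimple monodromy we prove instead a PBW theorem for intersection cohomology, for all reductive groups, in which the multiplicities are the $Z$-polynomials of matroids.
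\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The stack of local systems on a Riemann surface is singular, so its singular cohomology, its Borel--Moore homology and its intersection cohomology are three different things. Cohomological Donaldson--Thomas theory gives a precise structure theory for the second. This paper is about the third. We show that it has an equally precise structure theory when the stabilisers are abelian, and that for closed surfaces it is as complicated as the cohomology of arbitrary varieties over $\Qbar$.

\subsection{Character varieties and character stacks}
Let $\Sigma_g$ be a closed surface of genus $g\geq 2$. We write
\[
\JH\colon \Mst_{g,n}=\Hom(\pi_1(\Sigma_g),\Gl_n)/\Gl_n\longrightarrow \Msp_{g,n}
\]
for the morphism from the Betti stack to its coarse moduli space. The smooth, twisted version of $\Msp_{g,n}$ has cohomology of Hodge--Tate type \cite{HRV,Sh}. Its weight filtration is described by the P=W theorem \cite{MS,HMMS}:
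\begin{equation}
\label{PW}
W_{2k}=W_{2k+1}=P_k,
\end{equation}
where $P$ is the perverse filtration of the Hitchin system. Su \cite{Su} has recently extended \eqref{PW} to generic character varieties of punctured surfaces, for all reductive groups. The PI=WI conjecture of \cite{dCM} is the statement \eqref{PW} for the intersection cohomology $\IH(\Msp_{g,n})$ of the coarse space.
\smallbreak
Davison \cite{Da1} proposed a version of P=W for the Borel--Moore homology of the stack. It rests on the purity of the direct image of the dualising complex along $\JH$ \cite{Da2}. This direct image is built out of the intersection complexes of the spaces $\Msp_{g,r}$ and Tate twists, by taking a free Lie algebra and then a symmetric algebra \cite{DHS}. The Betti $\chi$-independence conjecture of \cite{Da1} predicts, in particular, that its cohomology is again Hodge--Tate.
\smallbreak
By a theorem of Kinjo \cite{Ki}, the direct image of the intersection complex of $\Mst_{g,n}$ is pure as well. So one may ask what its summands are, and whether $\IH(\Mst_{g,n})$ satisfies \eqref{PW}.

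\subsection{Closed surfaces}
We normalise the intersection complex $\IC_X$ to be the constant sheaf, in degree zero, on the smooth locus of $X$. We set $\BL=\HO_c(\BA^1,\BQ)$.
\smallbreak
Let $G$ be a connected semisimple group, and let $\rho\in \Hom(\pi_1(\Sigma_g),G)$ have closed orbit. Let $\Fh\subset\Fg$ be the Lie algebra of its centraliser. We define
\[
Y=\overline{\{\textrm{graph of }\ad\xi\;\colon\;\xi\in\Fh\}}\subset \Grass(\dim\Fg,\Fg\oplus\Fg).
\]
For $\Fh=\Fg$ this is the wonderful compactification of $\Fg$ introduced by Evens and Li \cite{EL}. Let $Y_k\subset Y$ be the locus of subspaces $S$ with
\[
(g-1)\dim\bigl(S\cap(0\oplus\Fg)\bigr)+\dim\bigl(S\cap(0\oplus\Fh)\bigr)=k.
\]

\begin{thmx}
\label{thmA}
Assume that $2g-2>\dim\Fh$. Near $\rho$, and up to a smooth factor, the intersection complex of $\Hom(\pi_1(\Sigma_g),G)$ is the transform of $\IC_Y$ given by Theorem \ref{local}. Its stalk $\IC_\rho$ satisfies
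\[
\IC_{\rho}\cong\bigoplus_k \HO_c(Y_k,\IC_Y)\otimes\BL^{k-\dim\Fh},\qquad\textrm{while}\qquad \IH(Y)\cong\bigoplus_k \HO_c(Y_k,\IC_Y).
\]
Both are isomorphisms of graded pure Hodge structures.
\end{thmx}

So, up to regrading and Tate twists, the local intersection cohomology does not depend on the genus. We say that a simple Hodge structure $V$ \textit{occurs} in a graded mixed Hodge structure $H$ if some Tate twist of $V$ is a summand of $\Gr^W\!H$. The next theorem needs no large genus assumption.

\begin{thmx}
\label{thmB}
Let $g\geq 2$. Let $V$ be a simple Hodge structure that occurs in the cohomology of a smooth projective variety defined over $\Qbar$. Then $V$ occurs in $\IH(\Mst_{g,n})$ for some $n$.
\end{thmx}

Taking for $V$ the first cohomology of an elliptic curve, we find that $\IH(\Mst_{g,n})$ has nonzero pieces of odd weight. So no filtration $P$ whatsoever satisfies \eqref{PW} on the intersection cohomology of the stack.

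\subsection{A PBW theorem}
The Hodge structures in Theorem \ref{thmB} come from local systems with repeated summands. These disappear if we puncture the surface and ask for regular monodromy. Let $G$ be any connected reductive group and let $g\geq 0$. Let $\Mst$ be the stack of $G$-local systems on a punctured genus $g$ surface, with local monodromies in fixed semisimple conjugacy classes. We assume that one class is \textit{strongly regular}, meaning that its centraliser is a maximal torus $T$. We make no genericity assumption, so $\Mst$ may be singular.
\smallbreak
In \S\ref{torus_sec} we attach to $\Mst$ a finite set of \textit{faces} $\alpha$, which index the loci of local systems fixed by subtori $H_\alpha\subset T$. A face determines:
\begin{itemize}
\item a variety $\widetilde{\Msp}_\alpha$ with finite quotient singularities, which is a generic GIT quotient of this locus, with a projective morphism $\pi_\alpha$ to the coarse space of $\Mst$;
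\item a list of $n_\alpha$ characters of $H_\alpha$, forming a matroid $\sM_\alpha$ of rank $r_\alpha$;
\item the closure $Y_\alpha$ of the image of $\Fh_\alpha$ in $(\BP^1)^{n_\alpha}$ under these characters.
\end{itemize}

\begin{thmx}
\label{thmC}
There is an isomorphism of complexes of mixed Hodge modules
\[
\JH_*\IC_{\Mst}\cong\bigoplus_\alpha \pi_{\alpha,*}\BQ_{\widetilde{\Msp}_\alpha}\otimes\HO(\pt/H_\alpha)\otimes\IH(Y_\alpha)\otimes\BL^{n_\alpha-r_\alpha}.
\]
\end{thmx}

The integrality theorem for Borel--Moore homology \cite{BDIKP} has the same shape, without the factor $\IH(Y_\alpha)$. This factor is of Tate type, and its Poincar\'e polynomial is the $Z$-polynomial of $\sM_\alpha$ \cite{PXY}. We also compute the weight-graded pieces of the constant sheaf of $\Mst$, in terms of inverse Kazhdan--Lusztig polynomials (Theorem \ref{PBW}).

\subsection{Earlier work, and limits of the results}
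The closest precedent for Theorem \ref{thmC} is the calculation by Proudfoot and Webster \cite{PWe} of the intersection cohomology of hypertoric varieties, which are the coarse spaces of our local models. Like them, and like \cite{EPW}, we use the recursion of Kazhdan and Lusztig. Fourier transforms of moment map fibres appear in Hausel's point counts \cite{Ha} and underlie dimensional reduction. The additional step in Theorem \ref{thmA} is to compactify the Lie algebra. For Theorem \ref{thmB} we use the variety of reductions of Iliev and Manivel \cite{IM}, and we encode incidence conditions in graded algebras, in the spirit of \cite{Va,Er}.
\smallbreak
We do not know whether Theorem \ref{thmA} holds without the bound on the genus, and we do not give a closed formula for the Betti numbers of $Y$. We make no claim about modified versions of P=W that allow odd weights.

\section{Background from Hodge theory}
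\subsection{Conventions}
We work with algebraic mixed Hodge modules \cite{Sa}, and all functors are derived. On quotient stacks we use the equivariant theory, defined through finite-dimensional approximations to the Borel construction. For equidimensional $X$, the complex $\IC_X$ is the sum of the intersection complexes of the components. It is pure of weight zero. We write $q$ for the class of $\BL$ in Grothendieck groups, which we complete with respect to the weight. We use the following facts.
\begin{enumerate}
\item[(H1)] A pure complex is a direct sum of shifted intersection complexes of polarisable variations of Hodge structure. A pure complex of weight zero is determined, up to isomorphism, by its class in the Grothendieck group \cite{Sa}.
\item[(H2)] If $C$ is an affine cone of pure dimension $d>0$, then $\IH(C)$ is the stalk of $\IC_C$ at the vertex. It is therefore pure, and it vanishes in degrees $\geq d$.
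\item[(H3)] If a reductive group $H$ acts on an affine variety $Z$, then direct image along $Z/H\to Z/\!\!/H$ preserves purity and commutes with base change \cite{Ki}.
\item[(H4)] Let $\BC^*$ act linearly on a projective variety $Y$. If $Y^+$ is the attracting set of a union of connected components of the fixed locus, then $\HO_c(Y^+,\IC_Y)$ is pure \cite{Br}.
\end{enumerate}

\subsection{Monodromy along strata}
\begin{lemma}
\label{const}
Let $S$ be a smooth connected locally closed subvariety of an equidimensional variety $Z$. Assume that, analytically locally along $S$, the pair $(Z,S)$ is isomorphic to $(S\times C,S\times\{0\})$ for an affine cone $C$. Let $S'\to S$ be a finite \'etale cover, over which the normal cone of $S$ is a bundle with fibre $C$ and connected linear structure group. Then the pullback of $\Ho^j(\IC_Z)$ to $S'$ is the constant variation with fibre $\IH^j(C)$.
\end{lemma}
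\begin{proof}
Consider the deformation of $Z$ to the normal cone of $S$. As $C$ is a cone, the total space is locally isomorphic to $S\times\BA^1\times C$ along $S\times\BA^1$. So the cohomology sheaves of its intersection complex restrict to admissible variations on $S\times \BA^1$. On $S'\times\{0\}$ they have fibre $\IH^j(C)$ and trivial monodromy, since a connected group acts trivially on $\IH(C)$. So they have trivial monodromy on $S'\times\BA^1$, and they are constant by the theorem of the fixed part. Now restrict to $S'\times\{1\}$.
\end{proof}

\subsection{Components of fixed loci}
The next lemma is a complement to the localisation theorems of \cite{Kir,Br}. It applies to every irreducible component of the fixed locus, including those contained in the singular locus.

\begin{lemma}
\label{fixed}
Let a torus $T$ act linearly on an irreducible projective variety $Y$, and let $F$ be an irreducible component of $Y^T$. Every simple Hodge structure that occurs in $\IH(F)$ occurs in $\IH(Y)$.
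\end{lemma}
\begin{proof}
Passing to a generic cocharacter, we assume that $T=\BC^*$. Write $\HO(\pt/T)=\BQ[u]$, and let $i\colon Y^T\hookrightarrow Y$ be the inclusion. Let $K^!$ and $K^*$ be the direct images of $i^!\IC_Y$ and $i^*\IC_Y$ along $Y^T/T\to Y^T$. This morphism is approximated by the projective morphisms $Y^T\times\BP^m\to Y^T$. So $K^!$ has weights $\geq 0$ and $K^*$ has weights $\leq 0$.

Since $T$ acts with finite stabilisers on $Y\setminus Y^T$, the cone of $K^!\to K^*$ is bounded. Hence the perverse truncation $A={}^{\mathfrak{p}}\tau^{\geq m}K^*$ is pure for $m\gg0$. For $j\gg 0$ we have $\Ho^j(A)=\Ho^j(K^*)$, and the localisation theorem gives $\HO^j(Y^T,A)\cong\IH^j_T(Y)$.

We claim that the image of $u^j$ in $\Ho^{2j}(K^*)$ is nonzero at every point $y\in Y^T$. The stalk of $K^*$ is the abutment of a spectral sequence of mixed Hodge structures with
\[
E_2^{a,b}=\HO^a(\pt/T)\otimes\Ho^b(\IC_Y)_y.
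\]
This term has weights $\leq a+b$. The class $u^j\otimes 1$ has weight $2j$, so it is not hit by a differential from total degree $2j-1$. This proves the claim.

For large $j$, then, the variation $\Ho^{2j}(A)$ on a dense open subset of $F$ contains $\BQ(-j)$. As $F$ is an irreducible component of $Y^T$, (H1) shows that $\IC_F\otimes\BL^j$ is a summand of $A$. So $\IH(F)\otimes\BL^j$ is a summand of $\IH_T(Y)$. Finally, $\IH_T(Y)$ is filtered by subquotients of $\IH(Y)\otimes\BQ[u]$.
\end{proof}

\section{Moment maps and the Fourier transform}
\subsection{The local theorem}
Let $H$ be a connected reductive group of dimension $r$. Let $N$ be a representation of dimension $n$ on which $\Fh$ acts faithfully. The zero fibre of the moment map is
\[
Z=\{(x,\eta)\in N\oplus N^*\;\colon\;\eta(\xi x)=0\textrm{ for all }\xi\in\Fh\}.
\]
Sending $\xi$ to its graph identifies $\Fh$ with a dense open subset of a closed subvariety $Y\subset\Grass(n,N\oplus N)$. Let $E$ be the tautological bundle on $Y$. It comes with morphisms
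\[
Y\xleftarrow{\;p\;}E\xrightarrow{\;\pi\;}N\oplus N,
\]
and $\pi$ is projective. We write $(x,v)$ for points of $N\oplus N$. The group $\BC^*$ acts on this diagram by scaling $v$. We set
\[
Y_k=\{S\in Y\;\colon\;\dim(S\cap(0\oplus N))=k\}.
\]
\begin{definition}
The representation $N$ is \textit{large} if $\dim(S\cap S')<n-r$ for all distinct $S,S'\in Y$.
\end{definition}
For example, if $\Fh$ acts faithfully on $N_0$, then $N_0^{\oplus m}$ is large for $m>r$, and $Y$ does not depend on $m$.
\smallbreak
We need a Fourier transform that is defined on mixed Hodge modules, and we use the kernel of \cite{Wa}. Let $B$ be the direct image of $\BQ$ along $\BA^1\setminus\{1\}\hookrightarrow\BA^1$. Let $b\colon N\times N\times N^*\to\BA^1$ be the function $b(x,v,\eta)=\eta(v)$. For a complex $K$ on $N\oplus N$ we define the complex
\[
\FT(K)=\pr_{13,!}(\pr_{12}^*K\otimes b^*B)
\]
on $N\oplus N^*$.

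\begin{theorem}
\label{local}
Assume that $N$ is large. Then $Z$ is an irreducible complete intersection of dimension $2n-r$, and
\begin{equation}
\label{ICZ}
\IC_Z\otimes\BL^r\cong\FT(\pi_*p^*\IC_Y).
\end{equation}
Each $\HO_c(Y_k,\IC_Y)$ is pure, and
\begin{equation}
\label{IHZ}
\IH(Z)\cong\bigoplus_k\HO_c(Y_k,\IC_Y)\otimes\BL^{k-r},\qquad \IH(Y)\cong\bigoplus_k\HO_c(Y_k,\IC_Y).
\end{equation}
\end{theorem}

\subsection{Proof of the local theorem}
We start with two lemmas.
\begin{lemma}
\label{FS}
On complexes that are equivariant for the scaling of $v$, the functor on constructible complexes underlying $\FT$ is the Fourier--Sato transform in $v$. In particular it is faithful on such complexes, and $\FT[n]$ sends those that are simple perverse sheaves to simple perverse sheaves.
\end{lemma}
\begin{proof}
The Fourier--Sato transform is given by the same formula, with $B$ replaced by the constant sheaf on the closed half plane $\{\mathrm{Re}\,z\leq 0\}$. This is the restriction of $B$ to that half plane, so there is a natural morphism between the two transforms. Up to a shift, the stalk of its cone at $(x,\eta)$ is
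\[
\HO_c\bigl(\{\mathrm{Re}\,z>0\},L\otimes B\bigr),\qquad L=\eta_!(K|_{\{x\}\times N}).
\]
By equivariance, the cohomology sheaves of $L$ are constant on the open half plane. The compactly supported cohomology of $B$ on the open half plane is the costalk of $B$ at $1$, which is zero. So the cone vanishes. The remaining statements are \cite[Thm.3.7.9, Prop.10.3.18]{KS}.
\end{proof}

\begin{lemma}
\label{small}
If $N$ is large, then $\pi$ is birational onto its image and $\pi_*p^*\IC_Y\cong\IC_{\pi(E)}$.
\end{lemma}
\begin{proof}
For a subvariety $Y'\subset Y$ of dimension $a$, largeness gives
\begin{equation}
\label{pairs}
\dim\{(S,S',w)\;\colon\;S,S'\in Y',\ S\neq S',\ w\in S\cap S'\}\leq 2a+n-r-1.
\end{equation}
For $Y'=Y$ this is less than $\dim E=n+r$, which proves birationality.

The complex $K=\pi_*p^*\IC_Y[n+r]$ is Verdier self-dual up to a twist. So it remains to show that the support of $\Ho^i(K)$ has dimension less than $-i$ for $i>-n-r$. Choose a stratification of $Y$ adapted to $\IC_Y$, with open stratum $\Fh$. On a stratum $Y'$ of dimension $a$, the complex $\IC_Y$ lies in degrees $\leq r-a-\epsilon$. Here $\epsilon=0$ for the open stratum and $\epsilon=1$ otherwise.

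Let $D$ be the set of $w$ for which $\{S\in Y'\colon w\in S\}$ is nonempty of dimension $f$. The stratum $Y'$ contributes to the stalks of $K$ along $D$ only in degrees
\[
i\leq 2f-a-n-\epsilon.
\]
If $f>0$, then \eqref{pairs} gives $\dim D+2f\leq 2a+n-r-1$, and so $i+\dim D\leq a-r-1<0$. If $f=0$, then $\dim D\leq a+n$, and so $i+\dim D\leq-\epsilon$. The only remaining case is $f=\epsilon=0$, where $i\leq -n-r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For $\xi\neq0$, the graphs of $\xi$ and of $0$ meet in $\ker\xi$. By largeness, the set of pairs $(\xi,x)$ with $\xi\neq 0$ and $\xi x=0$ therefore has dimension at most $n-1$. So for $s\geq 1$, the locus of $x\in N$ with $s$-dimensional stabiliser has dimension at most $n-1-s$. The fibres of $Z\to N$ over this locus have dimension $n-r+s$, so its preimage has dimension less than $2n-r$. Over the locus $s=0$, the variety $Z$ is a vector bundle of rank $n-r$. As $Z$ is cut out by $r$ equations, it is an irreducible complete intersection of dimension $d=2n-r$. In particular $\BQ_Z[d]$ is perverse.
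\smallbreak
Let $a\colon\Fh\times N\to N\oplus N$ be the restriction of $\pi$, so that $a(\xi,x)=(x,\xi x)$. By base change, $\FT(a_!\BQ)$ is the compactly supported direct image to $N\oplus N^*$ of the pullback of $B$ along $(\xi,x,\eta)\mapsto\eta(\xi x)$. Away from $Z$ this function is a nonzero linear form in $\xi$, and $\HO_c(\BA^1,B)=0$. Over $Z$ it vanishes identically. Thus
\[
\FT(a_!\BQ)\cong\BQ_Z\otimes\BL^r.
\]
The open embedding $\Fh\subset Y$ gives a morphism $a_!\BQ\to\pi_*p^*\IC_Y$, which is generically an isomorphism. Applying $\FT$, we obtain a morphism
\[
\BQ_Z[d]\longrightarrow P=\FT(\pi_*p^*\IC_Y)\otimes\BL^{-r}[d].
\]
By Lemmas \ref{FS} and \ref{small}, $P$ is a mixed Hodge module with simple underlying perverse sheaf, and the morphism is nonzero. So it is surjective, and $P$ is supported on $Z$. Since $\HO^{-d}(Z,P)\neq 0$, the support of $P$ is all of $Z$. Being simple and generically a quotient of $\BQ_Z[d]$, it is $\IC_Z[d]$. This proves \eqref{ICZ}.
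\smallbreak
Now take the stalk of \eqref{ICZ} at the origin. By (H2) and base change,
\[
\IH(Z)\otimes\BL^r\cong\HO_c\bigl(\pi^{-1}(0\oplus N),p^*\IC_Y\bigr).
\]
Over $Y_k$, the variety $\pi^{-1}(0\oplus N)$ is a vector bundle of rank $k$. When $v$ is scaled to zero, a subspace $S$ tends to $\pr_1(S)\oplus(S\cap(0\oplus N))$. So $Y_k$ is the attracting set of a union of connected components of $Y^{\BC^*}$, and $\HO_c(Y_k,\IC_Y)$ is pure by (H4). The long exact sequences for the closed subsets $\bigcup_{l\geq k}Y_l$, and for their preimages, then have zero connecting morphisms for reasons of weight. Polarisable pure Hodge structures are semisimple, so \eqref{IHZ} follows.
\end{proof}

\begin{remark}
Let $H=\PGl_2$ and $N=\mathfrak{sl}_2^{\oplus g}$ with $g\geq2$. This is large, by the parity argument in \S\ref{proofA}. Here $Y\cong\BP^3$ \cite{EL}, with $Y_0=\BA^3$ and $Y_{2g}=\BP^2$. So $\IH(Z)$ has class $1+q^{2g-3}(1+q+q^2)$. For $g=2$ this can be checked directly. In that case $Z$ is the variety of linear maps from $\BC^3$ to a symplectic $\BC^4$ with isotropic image. It has a small resolution by a vector bundle over the Lagrangian Grassmannian, which has class $1+q+q^2+q^3$.
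\end{remark}

\section{The Betti stack of a closed surface}
\subsection{Local structure}
\label{proofA}
\begin{proof}[Proof of Theorem \ref{thmA}]
Let $H$ be the identity component of the centraliser of $\rho$, which is reductive. By \cite{GM} and \cite[Cor.2.4]{Si1}, together with Artin approximation, $\Hom(\pi_1(\Sigma_g),G)$ is \'etale locally at $\rho$ the product of a smooth variety and the zero fibre of the moment map of the symplectic $H$-representation $\HO^1(\Sigma_g,\Fg_\rho)$.

We have $\HO^0(\Sigma_g,\Fg_\rho)=\Fh$ and $\HO^2(\Sigma_g,\Fg_\rho)=\Fh^*$. Taking the Euler characteristic in the representation ring of $H$ gives
\[
\HO^1(\Sigma_g,\Fg_\rho)\cong N\oplus N^*,\qquad N=\Fg^{\oplus (g-1)}\oplus\Fh.
\]
We may take this isomorphism to be symplectic, since a complex symplectic representation of a reductive group is determined by its underlying representation. As $\Fh$ is a summand of $\Fg$, the varieties $Y$ and $Y_k$ attached to $N$ are those of the introduction.

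The graphs of the operators $\ad\xi$ are maximal isotropic in $\Fg\oplus\Fg$ for the quadratic form $\kappa(x,v)$, where $\kappa$ is the Killing form. Since $Y$ is connected, all of its points lie in one family of maximal isotropic subspaces. So two distinct points of $Y$ meet in even codimension, hence in codimension at least $2$. The corresponding subspaces of $N\oplus N$ meet in codimension at least $2g-2>\dim\Fh$. So $N$ is large, and Theorem \ref{local} applies.
\end{proof}

\subsection{The compactified Lie algebra}
Let $Y(d)\subset\Grass(d^2,\gl_d\oplus\gl_d)$ be the variety $Y$ for the adjoint action of $\PGl_d$ on $\gl_d$. Let $R\subset\Grass(d,\gl_d)$ be the closure of the set of Cartan subalgebras, which is the variety of reductions of \cite{IM}. Its points are commutative unital subalgebras of $\End(\BC^d)$.

\begin{lemma}
\label{red}
The morphism $\Fa\mapsto\Fa\oplus\Fa^{\perp}$, defined using the trace form, identifies $R$ with a connected component of $Y(d)^{\BC^*}$.
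\end{lemma}
\begin{proof}
By isotropy, every fixed point has the form $\Fa\oplus\Fa^\perp$, and $\dim\Fa$ is locally constant. If $\xi$ is regular semisimple with centraliser $\Ft$, then the graph of $\ad(t\xi)$ tends to $\Ft\oplus\Ft^\perp$ as $t\to\infty$. So $R$ embeds in the locus $\dim\Fa=d$.

Conversely, a point of this locus is a limit of graphs of regular semisimple elements $\xi_i$. These graphs contain $\Ft_i\oplus0$, with $\Ft_i$ the centraliser of $\xi_i$. Any limit of the $\Ft_i$ is thus contained in $\Fa$, and equals it by dimension.
\end{proof}

We call a commutative algebra of dimension $d$ \textit{smoothable} if its regular representation is a point of $R$. This is a closed condition in flat families, and it holds for $\BC^d$.

\begin{lemma}
\label{smoothable}
Let $A'$ be a nonzero quotient of $A_0=\BC[z_1,\ldots,z_m]/(z_1^2,\ldots,z_m^2)$. Let $A$ be the trivial square-zero extension of $A'$ by $2^m-\dim A'$ copies of its residue field. Then $A$ is smoothable.
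\end{lemma}
\begin{proof}
The equations $z_i^2=tz_i$ show that $A_0$ is smoothable. Write $A'=A_0/I$. The algebra $A_0$ degenerates to its $I$-adic associated graded algebra $A'\oplus J$, where $J=\bigoplus_{k\geq1}I^k/I^{k+1}$. Scaling the product $J\otimes J\to J$ to zero gives a degeneration to the trivial square-zero extension of $A'$ by the module $J$. Finally $J$ degenerates to its semisimplification, which gives $A$.
\end{proof}

\begin{proposition}
\label{murphy}
Let $X$ be an irreducible variety over $\Qbar$. For some $d$, there is a torus acting linearly on $Y(d)$ whose fixed locus has an irreducible component stably birational to $X$ over $\Qbar$.
\end{proposition}
\begin{proof}
Given finite sets $I,J$ and a subset $\Delta\subset I\times J$, let $\mathrm{Inc}$ be the variety of tuples of points $(p_i)_{i\in I}$ and lines $(l_j)_{j\in J}$ in $\BP^2$ such that $p_i\in l_j$ for $(i,j)\in\Delta$. The realisation space of any simple rank three matroid is open in such a variety. By Mn\"ev's theorem \cite[Thm.I.14]{La}, for every affine scheme $X_0$ of finite type over $\BZ$ there is such a realisation space that is, modulo $\PGl_3$, an open subset of some $X_0\times\BA^l$ surjecting onto $X_0$. So we can choose $I,J,\Delta$ such that $\mathrm{Inc}$ has an irreducible component stably birational to $X$.
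\smallbreak
Set $m=|I|+|J|+3$ and $d=2^m$. We define a vector space $W$, graded by the free abelian group on symbols $e_0,e_i,e_j,f_1,\ldots,f_c$. Its nonzero pieces have the following dimensions, where $i\in I$ and $j\in J$, and where $(i,j)\in\Delta$ whenever both appear.
\[
\begin{array}{c|ccccccccc}
\textrm{degree}&0&e_i&e_j&e_i+e_j&e_0&e_0+e_i&e_0+e_j&e_0+e_i+e_j&f_k\\ \hline
\textrm{dimension}&1&1&1&1&3&2&1&1&1
\end{array}
\]
We choose $c$ so that $\dim W=d$, and we fix $0\neq w_0\in W_0$. Let $U$ be the variety of graded commutative associative algebra structures on $W$, with unit $w_0$, that are generated by the pieces of degrees $e_0,e_i,e_j,f_k$. Here commutativity involves no signs.

Choose bases $x_i,x_j$ of $W_{e_i},W_{e_j}$. In an algebra from $U$, multiplication by $x_i$ and $x_j$ gives surjections $W_{e_0}\to W_{e_0+e_i}$ and $W_{e_0}\to W_{e_0+e_j}$. Their kernels are a point $p_i$ and a line $l_j$ in $\BP(W_{e_0})$. For degree reasons, the only associativity conditions are
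\[
x_i(x_jw)=x_j(x_iw)=(x_ix_j)w,\qquad w\in W_{e_0},\ (i,j)\in\Delta.
\]
They force $p_i\in l_j$. Conversely, suppose that the surjections are given and satisfy these incidences. Then the algebra is determined by the free choice, for each $(i,j)\in\Delta$, of a nonzero element $x_ix_j$ and an isomorphism $x_i\colon W_{e_0+e_j}\to W_{e_0+e_i+e_j}$. So $U\to\mathrm{Inc}$ is a Zariski locally trivial bundle whose fibre is a product of general linear groups. In particular $U$ has an irreducible component stably birational to $X$.
\smallbreak
Let $T\subset\Gl(W)$ be the torus defined by the grading. The points $\Fa\in R^T$ with $\Fa w_0=W$ form an open subset of $R^T$. Via the isomorphism $\Fa\cong W$, they are exactly the smoothable graded algebra structures on $W$ with unit $w_0$.

Every algebra in $U$ has the form described in Lemma \ref{smoothable}. Indeed the $m$ generators in degrees $e_0,e_i,e_j$ square to zero, and the pieces of degree $f_k$ are annihilated by the maximal ideal. So $U$ is open in $R^T$. By Lemma \ref{red} it is open in $Y(d)^{T\times\BC^*}$, and we take the closure of the component found above.
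\end{proof}

\begin{proposition}
\label{occurs}
Every $V$ as in Theorem \ref{thmB} occurs in $\IH(Y(d))$ for some $d$.
\end{proposition}
\begin{proof}
Choose an irreducible smooth projective variety $X$ over $\Qbar$, of minimal dimension, such that a twist $V'$ of $V$ is contained in some $\HO^k(X)$. For a dense open subset $X^\circ\subset X$ defined over $\Qbar$, the kernel of $\HO^k(X)\to\HO^k(X^\circ)$ is the Gysin image of the cohomology of a resolution of $X\setminus X^\circ$ \cite[Cor.8.2.8]{De}. By minimality, $V'$ injects into $\HO^k(X^\circ)$.

Let $F$ be the component given by Proposition \ref{murphy}. There is a smooth variety $F^\circ$ over $\Qbar$ which is open and dense in both $F\times\BP^a$ and $X\times\BP^b$, for some $a,b$. Restricting further to a general slice $X\times\{\pt\}$, we see that $V'$ injects into $W_k\HO^k(F^\circ)$. This group is the image of the cohomology of a resolution of $F\times\BP^a$ which is an isomorphism over $F^\circ$. By the decomposition theorem it is also the image of $\IH^k(F\times\BP^a)$. So $V$ occurs in $\IH(F)$, and we conclude by Lemma \ref{fixed}.
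\end{proof}

\subsection{From local to global}
Fix $g\geq2$. The variety $\Msp_{g,r}$ is irreducible, of dimension $(2g-2)r^2+2$, and its simple locus is smooth and dense \cite[Sec.11]{Si2}. A \textit{type} $\tau$ is an unordered list $(r_1,d_1),\ldots,(r_k,d_k)$ with $\sum r_id_i=n$. The stratum $S_\tau\subset\Msp_{g,n}$ consists of the local systems $\bigoplus F_i^{\oplus d_i}$, with the $F_i$ simple, distinct, and of rank $r_i$. Its closure is the image of the finite morphism
\[
\nu_\tau\colon\Msp_\tau=\prod_i\Msp_{g,r_i}\to\Msp_{g,n},\qquad (F_i)_i\mapsto\bigoplus_i F_i^{\oplus d_i}.
\]
Let $\Gamma_\tau$ be the group of permutations of the indices that preserve the pairs $(r_i,d_i)$. The tuples of distinct simple local systems form a $\Gamma_\tau$-cover $S'_\tau\to S_\tau$.

\begin{proposition}
\label{shape}
There are graded pure Hodge structures $W_\tau$, with actions of $\Gamma_\tau$, such that
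\[
\JH_*\IC_{\Mst_{g,n}}\cong\bigoplus_\tau\bigl(\nu_{\tau,*}\IC_{\Msp_\tau}\otimes W_\tau\bigr)^{\Gamma_\tau}.
\]
Moreover the stalks of $\nu_{\tau,*}\IC_{\Msp_\tau}$ are of Tate type.
\end{proposition}
\begin{proof}
Write $K=\JH_*\IC_{\Mst_{g,n}}$, which is pure by (H3). Let $x\in S_\tau$. By \cite[Thm.5.11]{Da2}, the morphism $\JH$ is modelled \'etale locally at $x$ on $Z_x/H\to Z_x/\!\!/H$. Here $H=\prod_i\Gl_{d_i}$, and $Z_x$ is the zero fibre of the moment map on
\[
\bigoplus_{i,j}\Ext^1(F_i,F_j)\otimes\Hom(\BC^{d_i},\BC^{d_j}).
\]
The variety $Z_x$ is the product of the $H$-invariant subspace, which models the stratum, and a cone. So the cohomology sheaves of $K$ are locally constant on $S_\tau$. By contraction and the purity in (H2),
\begin{equation}
\label{stalk}
K_x\cong\IH_H(Z_x)\cong\IH(Z_x)\otimes\HO(\pt/H).
\end{equation}

In families, the second isomorphism describes the graded pieces of the Leray filtration. Over $S'_\tau$ the factor $\HO(\pt/H)$ has trivial monodromy, since the factors of $H$ are ordered. For the other factor, consider the locus of semisimple representations of type $\tau$ in $\Hom(\pi_1(\Sigma_g),\Gl_n)$. Once the summands are ordered, its normal cone has structure group
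\[
H\times\prod_i\Sp(\Ext^1(F_i,F_i))\times\prod_{i<j}\Gl(\Ext^1(F_i,F_j)).
\]
This group is connected, so $\IH(Z_x)$ has trivial monodromy by Lemma \ref{const}. The cohomology sheaves of $K$ on $S_\tau$ are pure variations, hence semisimple. So they become constant on $S'_\tau$.

By (H1), $K$ is a sum of shifted intersection complexes of variations on the strata. Each such variation is a summand of a cohomology sheaf of $K|_{S_\tau}$, so it comes from a Hodge structure with a $\Gamma_\tau$-action. Since $\nu_\tau$ is finite, the decomposition follows.

The complex $\IC_{\Msp_{g,r}}$ is, up to shift and twist, a summand of the direct image of the dualising complex of $\Mst_{g,r}$ \cite[Thm.6.6]{Da2}. The stalks of this direct image are the Borel--Moore homology groups of stacks of modules over preprojective algebras. These are of Tate type \cite[Thm.A]{Da3}, which gives the last statement.
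\end{proof}

\begin{lemma}
\label{tate}
Fix $d$. For $r\gg0$, the group $\IH^{4j}(\Msp_{g,r})$ contains $\BQ(-2j)$ for all $1\leq j\leq d$.
\end{lemma}
\begin{proof}
The complement of the simple locus $\Msp^{\mathrm{simp}}_{g,r}$ has codimension at least $(4g-4)(r-1)-2$. So for $r\gg0$ we may replace $\IH^{4j}(\Msp_{g,r})$ by $\HO^{4j}(\Msp^{\mathrm{simp}}_{g,r})$. The endomorphisms of the fibre at a base point form an algebraic vector bundle $\mathcal{E}$ on $\Msp^{\mathrm{simp}}_{g,r}$, and it is enough to show that $c_2(\mathcal{E})^j\neq0$.

We restrict to unitary local systems. By the Narasimhan--Seshadri theorem, it is enough to show nonvanishing on the stack of stable bundles of rank $r$ and degree zero on a genus $g$ curve. In the smooth stack of all bundles of this rank and degree, the class is nonzero by the theorem of Atiyah and Bott \cite{AB} that the cohomology is freely generated by tautological classes. The complement of the stable locus has codimension at least $(g-1)(r-1)$, so restriction is injective in degree $4j$ for $r\gg0$.
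\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $d$ as in Proposition \ref{occurs}. Choose $s\geq d$ such that Lemma \ref{tate} holds for all $r\geq s$, and set $n=sd$. Let $x=F^{\oplus d}$, with $F$ simple of rank $s$. Then $\dim\Ext^1(F,F)=2g'$, where $g'=1+(g-1)s^2>d^2$. So $Z_x$ is the variety $Z$ attached to the large representation $\gl_d^{\oplus g'}$ of $\PGl_d$. By Theorem \ref{local} and \eqref{stalk}, $V$ occurs in the stalk of $\JH_*\IC_{\Mst_{g,n}}$ at $x$.

By Proposition \ref{shape}, $V$ then occurs in $W_\tau$ for some type $\tau$ such that $x$ is in the image of $\nu_\tau$. For this type, every $r_i$ is a multiple of $s$, and $k\leq d$. For $1\leq i\leq k$, choose a class $a_i\in\IH^{4i}(\Msp_{g,r_i})$ spanning a copy of $\BQ(-2i)$. These classes have distinct even degrees. So the $\Gamma_\tau$-translates of $a_1\otimes\cdots\otimes a_k$ span a Tate twist of the regular representation inside $\IH(\Msp_\tau)$. It follows that $(\IH(\Msp_\tau)\otimes W_\tau)^{\Gamma_\tau}$ contains a shifted Tate twist of $W_\tau$. This group is a summand of $\IH(\Mst_{g,n})$, so $V$ occurs there.
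\end{proof}

\section{Torus actions and the PBW theorem}
\label{torus_sec}
\subsection{Faces}
Let $X$ be a smooth connected affine symplectic variety with an action of a torus $T$. Let $\mu$ be a $T$-invariant moment map. We allow it to take values in a torus, meaning that its local logarithms are moment maps. Let $Z$ be a nonempty fibre of $\mu$, and write $\JH\colon Z/T\to\Msp=Z/\!\!/T$.

\begin{definition}
A \textit{face} $\alpha$ consists of a subtorus $H_\alpha\subset T$ and a connected component $X_\alpha$ of $X^{H_\alpha}$ that meets $Z$, such that $H_\alpha$ is the largest subtorus acting trivially on $X_\alpha$. We write $\alpha\leq\beta$ if $X_\alpha\subset X_\beta$.
\end{definition}

We set $Z_\alpha=Z\cap X_\alpha$, which is a fibre of a moment map for $T/H_\alpha$. The weights of $H_\alpha$ on the normal bundle of $X_\alpha$ come in opposite pairs. Choosing one from each pair gives a list of $n_\alpha$ characters. We write $\sM_\alpha$ for their matroid, $r_\alpha$ for its rank, and $c_\alpha=n_\alpha-r_\alpha$. The variety $Y_\alpha$ is defined as in the introduction. The faces $\beta\geq\alpha$ correspond to the flats $F$ of $\sM_\alpha$, and $\sM_\beta$ is the contraction $\sM_\alpha/F$.

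For a generic character $\theta$ of $T/H_\alpha$, we set $\widetilde{\Msp}_\alpha=Z_\alpha/\!\!/_{\!\theta}(T/H_\alpha)$. Semistable points have finite stabilisers in $T/H_\alpha$, so the moment map is submersive at them. Hence $\widetilde{\Msp}_\alpha$ has finite quotient singularities. The morphism $\pi_\alpha\colon\widetilde{\Msp}_\alpha\to\Msp$ is projective, so $\pi_{\alpha,*}\BQ$ is pure.
\smallbreak
We recall three polynomials attached to a loopless matroid $\sM$ of rank $r$. All equal $1$ if $r=0$. Below, sums run over flats, and $\chi$ is the characteristic polynomial. For $r>0$, the Kazhdan--Lusztig polynomial \cite{EPW} is determined by $\deg P_\sM<r/2$ and
\begin{equation}
\label{KL}
q^rP_\sM(q^{-1})=\sum_F\chi_{\sM|F}(q)P_{\sM/F}(q).
\end{equation}
The inverse Kazhdan--Lusztig polynomial $Q_\sM$ \cite{GX} is determined by
\[
\sum_F(-1)^{r-\rk F}P_{\sM|F}\,Q_{\sM/F}=0.
\]
The $Z$-polynomial is $\sum_Fq^{\rk F}P_{\sM/F}(q)$. For $\sM=\sM_\alpha$ it is the class of $\IH(Y_\alpha)$ \cite{PXY}.

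\begin{theorem}
\label{PBW}
There is an isomorphism
\begin{equation}
\label{PBWiso}
\JH_*\IC_{Z/T}\cong\bigoplus_\alpha\pi_{\alpha,*}\BQ\otimes\HO(\pt/H_\alpha)\otimes\IH(Y_\alpha)\otimes\BL^{c_\alpha}.
\end{equation}
Moreover, writing $Q_{\sM_\alpha}=\sum_iQ_{\alpha,i}q^i$, we have
\begin{equation}
\label{weights}
\Gr^W\bigl(\BQ_Z[\dim Z]\bigr)\cong\bigoplus_{\alpha,i}\bigl(\IC_{Z_\alpha}[\dim Z_\alpha](-c_\alpha-i)\bigr)^{\oplus Q_{\alpha,i}}.
\end{equation}
\end{theorem}

A subtorus that acts trivially on $X$ splits off from $T$, and contributes the same factor to both sides of \eqref{PBWiso}. So we assume in the proof that there is none. Then $r_\alpha=\dim H_\alpha$.

\subsection{The local calculation}
Let $(\lambda_e)_{e\in E}$ be nonzero characters of a torus $H$ that span $\Fh^*$. Let $\sM$ be their matroid, with $n=|E|$ and rank $r$. We set
\[
Z(\sM)=\Bigl\{(x,y)\in\BC^E\oplus\BC^E\;\colon\;\sum_e x_ey_e\lambda_e=0\Bigr\}.
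\]
If $x$ has support $A\subset E$, then $y$ lies in a linear space of dimension $n-\rk A$. As $|A|-\rk A\leq n-r$, the variety $Z(\sM)$ is a complete intersection of dimension $2n-r$. By M\"obius inversion over the flats, its $E$-polynomial is
\begin{equation}
\label{count}
\sum_{A\subset E}(q-1)^{|A|}q^{n-\rk A}=q^{n-r}\sum_Fq^{|F|}\chi_{\sM/F}(q).
\end{equation}

Let $Z_\alpha^\circ\subset Z_\alpha$ be the open subset where the stabiliser has identity component $H_\alpha$. These subsets are smooth, and they partition $Z$.

\begin{lemma}
\label{slice}
Analytically locally along $Z_\alpha^\circ$, the variety $Z$ is isomorphic to $Z_\alpha^\circ\times Z(\sM_\alpha)$. The cohomology sheaves of $\IC_Z$ on $Z_\alpha^\circ$ are constant, with fibre $\IH(Z(\sM_\alpha))$.
\end{lemma}
\begin{proof}
Let $z\in Z_\alpha^\circ$. Write $T_zX=V_0\oplus V$, with $V_0$ the $H_\alpha$-invariant part. In equivariant Darboux coordinates, the $\Fh_\alpha$-component of $\mu$ is, up to a constant, the quadratic moment map of $V$. The components of $\mu$ along a complement of $\Fh_\alpha$ in $\Ft$ have independent differentials at $z$. These differentials vanish on $V$, by invariance. So we may use these components as some of the coordinates on $V_0$, which gives the first statement.

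The normal cone of $Z_\alpha^\circ$ is therefore the zero locus of the quadratic moment map in the normal bundle of $X_\alpha$. Its structure group is $\Sp(V)^{H_\alpha}$, a product of general linear groups. Now apply Lemma \ref{const}.
\end{proof}

\begin{proposition}
\label{matroid}
The Hodge structure $\IH(Z(\sM))$ is pure of Tate type, with class
\[
J_\sM(q)=\sum_Fq^{c_F}P_{\sM/F}(q),\qquad c_F=(n-|F|)-(r-\rk F).
\]
\end{proposition}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $I(u,v)$ be the $E$-polynomial of $\IH(Z(\sM))$, and put $q=uv$ and $d=2n-r$. The faces of $\BC^E\oplus\BC^E$ are the flats $F$, with $Z_F=Z(\sM|F)$. Write $e(-)$ for the $E$-polynomial of a variety. We compute $\IH_c(Z(\sM))$ stratum by stratum, using Lemma \ref{slice} and the inductive hypothesis. By (H2) and Poincar\'e duality, the result is
\begin{equation}
\label{rec}
q^dI(u^{-1},v^{-1})=I(u,v)+\sum_{F\neq\emptyset}e(Z_F^\circ)J_{\sM/F}(q).
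\end{equation}
The polynomial $J_\sM$ satisfies the same equation. Indeed, by \eqref{count} and \eqref{KL},
\begin{align*}
\sum_Fe(Z_F^\circ)J_{\sM/F}(q)&=\sum_Fe(Z_F)\,q^{c_F}P_{\sM/F}(q)\\
&=q^{n-r}\sum_{F'\subset F}q^{|F'|}\chi_{(\sM|F)/F'}(q)P_{\sM/F}(q)\\
&=\sum_{F'}q^{n+|F'|-\rk F'}P_{\sM/F'}(q^{-1})=q^dJ_\sM(q^{-1}).
\end{align*}
So $D=I-J_\sM$ satisfies $D(u,v)=q^dD(u^{-1},v^{-1})$.

By (H2), $I$ has total degree less than $d$ in $u,v$. So does $J_\sM$: the term $F=E$ is $1$, and for $F\neq E$ we have
\[
c_F+\deg P_{\sM/F}<n-|F|-(r-\rk F)/2\leq d/2.
\]
Hence $D=0$. By purity, the $E$-polynomial determines the Hodge numbers in each degree.
\end{proof}

\begin{remark}
This also computes the local intersection cohomology of $\Mst_{g,n}$, for every $g\geq2$, at a sum of distinct simple local systems of ranks $r_1,\ldots,r_k$. The matroid is that of the graph on $k$ vertices with $(2g-2)r_ir_j$ edges between $i$ and $j$.
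\end{remark}

\subsection{The global calculation}
\begin{lemma}
\label{constant}
For every face $\beta$, we have the equality of classes on $\Msp$
\[
[\JH_*\BQ_{Z_\beta/T}]=\sum_{\alpha\leq\beta}\frac{q^{n_\alpha-n_\beta}}{(1-q)^{r_\alpha}}\,[\pi_{\alpha,*}\BQ].
\]
\end{lemma}
\begin{proof}
Let $z\in Z^\circ_\gamma$ have closed orbit, with $\gamma\leq\beta$. By (H3) and contraction onto the closed orbit, the stalk of $\JH_*\BQ_{Z_\beta/T}$ at $z$ is $\HO(\pt/H_\gamma)$. Its class is $(1-q)^{-r_\gamma}$.

Let $\sM$, with ground set $E$, be the matroid of the normal bundle of $X_\gamma$ in $X_\beta$. The faces $\alpha\leq\beta$ containing $z$ correspond to the flats $F$ of $\sM$. We have $n_\alpha-n_\beta=|E\setminus F|$ and $r_\alpha=r_\gamma-\rk F$.

As $\mu$ is invariant, the whole fibre of $X_\alpha\to X_\alpha/\!\!/T$ through $z$ lies in $Z_\alpha$. By Luna's slice theorem, $\pi_\alpha^{-1}(z)$ is therefore a finite quotient of the central fibre of the Lawrence toric variety $(\BC^F\oplus\BC^F)/\!\!/_{\!\theta}(H_\gamma/H_\alpha)$. By \cite{HS}, the cohomology of this central fibre is generated by the Chern classes of characters, so the finite group acts trivially on it. Also by \cite{HS}, its class is the $h$-polynomial of the matroid dual to $\sM|F$, namely
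\[
h_F(q)=q^{|F|-\rk F}\sum_{A\textrm{ spanning }F}(q^{-1}-1)^{|A|-\rk F}.
\]

All of these stalks are quotients of the cohomology of a fixed classifying stack, $\pt/T$ or $\pt/(T/H_\alpha)$. So on the pieces of a suitable stratification of $\Msp$, all the cohomology sheaves involved are constant and of Tate type. It is thus enough to compare the classes of the stalks, and
\[
\sum_Fq^{|E\setminus F|}(1-q)^{\rk F}h_F(q)=q^{|E|}\sum_{A\subset E}(q^{-1}-1)^{|A|}=1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{PBW}]
By Lemma \ref{slice} and Proposition \ref{matroid}, the equality
\begin{equation}
\label{class}
[\IC_Z]=\sum_\beta q^{c_\beta}P_{\sM_\beta}(q)\,[\BQ_{Z_\beta}]
\end{equation}
holds after restriction to each $Z_\gamma^\circ$, and so it holds on $Z$. It also holds equivariantly. This is because $T$ is connected, so that equivariant mixed Hodge modules form a full subcategory closed under subquotients.

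We apply $\JH_*$ and Lemma \ref{constant}. The coefficient of $[\pi_{\alpha,*}\BQ]$ in $[\JH_*\IC_{Z/T}]$ is
\[
\sum_{\beta\geq\alpha}\frac{q^{n_\alpha-r_\beta}P_{\sM_\beta}(q)}{(1-q)^{r_\alpha}}=\frac{q^{c_\alpha}}{(1-q)^{r_\alpha}}\sum_Fq^{\rk F}P_{\sM_\alpha/F}(q).
\]
This is the class of $\BL^{c_\alpha}\otimes\HO(\pt/H_\alpha)\otimes\IH(Y_\alpha)$. Both sides of \eqref{PBWiso} are pure of weight zero, the left hand side by (H3). So they are isomorphic by (H1).
\smallbreak
Equation \eqref{class} holds for each $Z_\beta$ in place of $Z$. Inverting this triangular system gives
\[
[\BQ_Z]=\sum_\alpha(-1)^{r_\alpha}q^{c_\alpha}Q_{\sM_\alpha}(q)\,[\IC_{Z_\alpha}].
\]
Since $\dim Z-\dim Z_\alpha=2n_\alpha-r_\alpha$, the signs disappear when each complex is shifted by the dimension of its support. By Lemma \ref{slice}, $Z$ is a local complete intersection, so $\BQ_Z[\dim Z]$ is a mixed Hodge module. Its weight-graded pieces are semisimple, so they are determined by its class. This proves \eqref{weights}.
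\end{proof}

\subsection{Punctured surfaces}
\begin{proof}[Proof of Theorem \ref{thmC}]
Let $C_1,\ldots,C_l$ be the conjugacy classes, where $C_1$ is the class of $t^{-1}$ and $t$ has centraliser $T$. The smooth affine variety $D=G^{2g}\times C_2\times\cdots\times C_l$ is a quasi-Hamiltonian $G$-space \cite{AMM,Bo}, with two-form $\omega$ and moment map
\[
m=\prod_i[A_i,B_i]\prod_{j\geq2}M_j.
\]
We have $\Mst=m^{-1}(t)/T$. Let $X=m^{-1}(T^{\mathrm{reg}})$, which is affine. We recall the cross-section argument of \cite{AMM}, which shows that $X$ is symplectic.

By equivariance $m$ is transverse to $T^{\mathrm{reg}}$. So $X$ is smooth, and $T_xD=T_xX\oplus\Ft^\perp x$ for $x\in X$. The moment map identity shows that these summands are orthogonal for $\omega$. The kernel of $\omega_x$ consists of the vectors $\xi x$ with $\mathrm{Ad}_{m(x)}\xi=-\xi$, so it lies in $\Ft^\perp x$. The Cartan three-form vanishes on $T$. Hence $\omega|_X$ is closed and nondegenerate, and $m|_X$ is a torus-valued moment map. We conclude by applying Theorem \ref{PBW} to each connected component of $X$ that meets $m^{-1}(t)$.
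\end{proof}

\begin{remark}
Let $G=\Gl_n$ and $g\geq1$. A face parametrises direct sums of $k$ local systems, with $H_\alpha=(\BC^*)^k$. Up to parallel elements, $\sM_\alpha$ is the matroid of the complete graph on $k$ vertices. So $\IH(Y_\alpha)$ depends only on $k$, and it is given by the combinatorial formula of Ferroni and Larson \cite{FL}. For $k=2,3,4$ its class is $1+q$, $1+3q+q^2$ and $1+7q+7q^2+q^3$.
\end{remark}

\end{document}
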